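\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{On Chisini's problem for fibrations over the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that the discriminant curve $B$ of a generic morphism from a smooth projective variety of any dimension onto $\PP^2$ determines the mod $2$ vanishing cohomology of the fibres, in every characteristic other than $2$. Over $\CC$, the curve $B$ and one double covering of it determine the integral variation of Hodge structure on the vanishing cycles. For a family of curves of genus at least two whose vanishing cycles generate the homology of the fibre, they determine the family. In relative dimension zero the result gives Chisini's Conjecture in every characteristic other than $2$.
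\end{abstract}

\maketitle

Let $k$ be an algebraically closed field, $\operatorname{char}k\neq 2$, and let $X$ be a non-singular irreducible projective variety over $k$ of dimension $r+2\geq 2$. We say that a morphism $f:X\to\PP^2$ is {\it generic} if

$(i)$ the rank of $df$ is everywhere at least one, and the critical scheme $R\subset X$, given by the $2\times 2$ minors of $df$, is a non-singular irreducible curve;

$(ii)$ $f$ maps $R$ birationally onto a curve $B\subset\PP^2$;

$(iii)$ if $x\neq x'$ are points of $R$ with $f(x)=f(x')$, then the lines $df(T_xX)$ and $df(T_{x'}X)$ are different.
\newline
The curve $B$ is the {\it discriminant curve} of $f$. Such a morphism is flat of relative dimension $r$ and is smooth over $U=\PP^2\setminus B$. Two morphisms $f_i:X_i\to\PP^2$ are {\it equivalent} if $X_1$ and $X_2$ are isomorphic over $\PP^2$.

Condition $(iii)$ is automatic if $B$ has only ordinary nodes and cusps. Thus for $r=0$ the definition includes the generic coverings of the plane in the usual sense. For any $r$ it includes every morphism with irreducible critical curve whose singularities are folds and cusps in general position. We do not assume that $f$ is a linear projection.

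Chisini's problem asks how much of $f$ can be recovered from $B$. For $r=0$ and $k=\CC$, Chisini's Conjecture \cite{Chi} says that $B$ determines a generic covering if $\deg f\geq 5$. The bound is necessary, since the dual of a smooth cubic is the discriminant curve of three coverings of degree four and one of degree three \cite{Cat}. Kulikov \cite{Ku1} obtained a numerical criterion for uniqueness from the Hodge index theorem. Nemirovski \cite{Nem} combined it with the Bogomolov--Miyaoka--Yau inequality to prove the conjecture for $\deg f\geq 12$, and Kulikov \cite{Ku2} then proved it for generic linear projections. Other singularities of $B$ are discussed in \cite{Ku3}. The recent extension \cite{Ku4} to coverings of $\PP^n$ also requires degree at least $12$ or a linear projection. These arguments are confined to finite morphisms, and the Bogomolov--Miyaoka--Yau inequality is false in positive characteristic.

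For $r=1$ there is a classical model: a standard conic bundle over the plane is determined birationally by its discriminant curve and a double covering of this curve \cite{AM}. For curves of genus at least two, the general results known to us are finiteness theorems of Parshin--Arakelov type (see \cite{Ar}, \cite{Cap}). We show that the uniqueness statements for coverings and for conic bundles have analogues in every relative dimension.

Three invariants of $f$ are needed. First, let $\overline V(f)$ be the direct sum of the non-trivial composition factors of the local system $R^rf_*\FF_2$ on $U$. We shall see that it is irreducible or zero. Second, for $k=\CC$, let $V(f)\subset R^rf_*\QQ|_U$ be the local system of lattices spanned by the vanishing cycles. It is a variation of Hodge structure of weight $r$, equipped with the intersection form.

To define the third invariant, take $x\in R$ and choose affine coordinates $u,y$ near $f(x)$ such that $du$ does not vanish on $df(T_xX)$. Then $u\circ f$, again denoted by $u$, can be included in a system of local coordinates $u$, $z=(z_0,\dots,z_r)$ at $x$, and $f$ takes the form
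\begin{equation}\label{loc}
(u,z)\mapsto (u,y),\qquad y=F(u,z).
\end{equation}
The curve $R$ is given by the $r+1$ equations $F_z=0$, and at a point of $R$ the image of $df$ is the line $dy=F_u\,du$. If $f|_R$ is an immersion at $x$, then $u$ is a local coordinate on $R$, so that $\det F_{zz}(x)\neq 0$. Put
$$h(f)=\det F_{zz}|_R\in k(B)^*/k(B)^{*2}.$$
This class does not depend on $z$. Since $F_{zz}$ is a quadratic form on $\ker df$ with values in the normal line of $B$, a change of $u,y$ multiplies $h(f)$ by $a^{r+1}$, where $a\in k(B)^*$ does not depend on $f$. Hence the ratio $h(f_1)/h(f_2)$ is well defined for two morphisms with the same discriminant curve whose relative dimensions have the same parity. For $r=1$, the square root of $h(f)$ defines the double covering of $B$ formed by the two branches of the fibre at its node.

\begin{thm}\label{main}
Let $f_i:X_i\to\PP^2$, $i=1,2$, be generic morphisms of arbitrary relative dimensions $r_i$ with the same discriminant curve $B$.

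{\rm (a)} The local systems $\overline V(f_1)$ and $\overline V(f_2)$ are isomorphic.

{\rm (b)} Let $k=\CC$ and $r_1\equiv r_2 \pmod 2$. If $h(f_1)=h(f_2)$, then the integral variations of Hodge structure $V(f_1)$ and $V(f_2)$ are isomorphic up to a Tate twist. The isomorphism takes vanishing cycles to vanishing cycles and preserves the intersection form up to a sign, which is positive if $r_1=r_2$. Conversely, if the local systems $V(f_i)\otimes\QQ$ are non-zero and isomorphic, then $h(f_1)=h(f_2)$.

{\rm (c)} Let $k=\CC$ and $r_1=r_2=1$. Assume that a smooth fibre $C$ of $f_1$ has genus at least two and that the vanishing cycles generate $H_1(C,\ZZ)$. If $h(f_1)=h(f_2)$, then the two families of curves are isomorphic over the complement of a finite subset of $\PP^2$. If, in addition, all their fibres are irreducible, then $f_1$ and $f_2$ are equivalent.
\end{thm}

In (c) nothing is assumed about the genus or the monodromy of $f_2$. The corollaries at the end of the article show that $B$ alone determines a covering of degree at least five, in any characteristic other than $2$, and also determines a family of hyperelliptic curves. An example shows that it does not determine an arbitrary generic family of curves.

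Several ideas in the proof come from earlier work. For coverings, $h(f_1)/h(f_2)$ corresponds to the $2$-torsion class on $R$ used by Catanese \cite{Cat} in his criterion for equivalence, which is the model for (b). The fibre product of the two morphisms is the main tool of \cite{Ku1}; unlike there, we do not normalize it. Lemma \ref{van} uses Deligne's reduction of the diagonal to a linear subspace (see \cite{FL}). The comparison in Lemma \ref{hom} is a form of Sato's triangle from microlocal sheaf theory \cite{KS}, and the recovery of $\mathcal D$-modules from microlocal data modulo flat connections appears in \cite{DS}.

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
We attach a simple perverse sheaf $A_i$ to each $f_i$. We then compute $\Hom(A_1,A_2)$ as the space of sections of a rank one local system on the singular curve of $X_1\times_{\PP^2}X_2$. With coefficients in $\QQ$, this local system is given by $h(f_1)/h(f_2)$. With coefficients in $\FF_2$, every rank one local system is trivial.

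We begin with the geometry of the fibre product.

\begin{lem}\label{leg}
For a generic morphism $f$, the map
$$\nu:R\to\PP(T\PP^2),\qquad \nu(x)=(f(x),df(T_xX)),$$
is a closed embedding, and its image depends only on $B$. In the coordinates {\rm (\ref{loc})}, the map $(u,F_u):R\to\mathbb A^2$ is an immersion.
\end{lem}

\begin{proof}
By $(i)$, the $(r+1)\times(r+2)$ matrix $(F_{zu},F_{zz})$ has rank $r+1$ along $R$. A tangent vector to $R$ annihilated by $du$ and $dF_u$ has the form $(0,\dot z)$, where $F_{zz}\dot z=0$ and $F_{uz}\dot z=0$. Since $F_{zz}$ is symmetric, $\dot z$ is a linear relation between the rows of this matrix. Hence $\dot z=0$.

Locally $\nu=(u,F,F_u)$, so $\nu$ is an immersion. It is injective by $(iii)$. By $(ii)$, its image is the closure of the set of pairs $(p,T_pB)$, where $p$ is a smooth point of $B$.
\end{proof}

Using $\nu_1$ and $\nu_2$, we identify the critical curves $R_1$ and $R_2$ with one curve $R$, embedded diagonally in
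$$Z=X_1\times_{\PP^2}X_2 .$$
Put $s=\dim Z=r_1+r_2+2$, and let $Q\subset\mathbb A^s$ be the cone $w_1^2+\dots+w_s^2=0$.

\begin{lem}\label{sing}
The morphism $f_1\times f_2$ is transversal to the diagonal at all points of $Z\setminus R$. At every point of $R$, the pair $(Z,R)$ is \'etale locally isomorphic to $(Q\times\mathbb A^1,\{0\}\times\mathbb A^1)$. If $s$ is even, the two rulings of the transversal quadric form an unramified double covering of $R$, and this covering is given by the square root of $h(f_1)/h(f_2)$.
\end{lem}

For $s=2$ the rulings are understood to be the two branches of $Q$.

\begin{proof}
Transversality fails at $(x_1,x_2)\in Z$ exactly when the images of $df_1$ and $df_2$ do not span the tangent plane. This means that $x_i\in R_i$ and $\nu_1(x_1)=\nu_2(x_2)$, that is, $(x_1,x_2)\in R$.

At such a point write both morphisms in the form (\ref{loc}), with the same $u,y$. Then $Z$ is the hypersurface
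$$G(u,z,z')=F_1(u,z)-F_2(u,z')=0$$
in a non-singular variety of dimension $s+1$ with local coordinates $u,z,z'$. The critical scheme of $G$ has the equations
$$(F_1)_z=0,\qquad (F_2)_{z'}=0,\qquad (F_1)_u=(F_2)_u.$$
It is therefore the fibre product of $R_1$ and $R_2$ with respect to the two immersions $(u,(F_i)_u)$ of Lemma \ref{leg}. Its tangent space is the kernel of the Hessian of $G$, so this kernel has dimension at most one.

On the other hand, $G$ and $dG$ vanish on the non-singular curve $R$. Thus, if $w_1,\dots,w_s$ are local equations of $R$, we have $G=\sum a_{jl}w_jw_l$ with a symmetric matrix of regular functions $a_{jl}$. The bound on the kernel shows that this matrix is invertible. Diagonalizing it and extracting square roots of units gives the required normal form.

For even $s$ the rulings are separated by the square root of $\det(a_{jl})$. At a general point of $R$ the slice $u=\mathrm{const}$ is transversal to $R$, and the Hessian of $G$ on it is $(F_1)_{zz}\oplus(-(F_2)_{z'z'})$. Modulo squares, its determinant is $h(f_1)/h(f_2)$.
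\end{proof}

From now on $P=\PP^2$, and $\FF$ is one of two coefficient fields. Either $\FF=\FF_2$ and we use the \'etale topology, or $k=\CC$, $\FF=\QQ$, and we use the classical topology. All complexes are bounded and constructible, $D$ denotes Verdier duality, and Tate twists are omitted. The {\it constituents} of a complex are the composition factors of its perverse cohomology sheaves. Besides the general formalism of \cite{BBD}, we use two standard facts.

\smallskip
(A) If $W$ is affine and $E\in{}^pD^{\geq 0}(W)$, then $H^j_c(W,E)=0$ for $j<0$ (Artin's theorem, \cite[4.1]{BBD}).

(V) The vanishing cycle functor of a regular function commutes with proper direct images and, suitably shifted, is exact for the perverse $t$-structure (\cite[\S 4]{Ill}, \cite[10.3]{KS}).

\begin{lem}\label{const}
For a generic morphism $f$, the complex $K=Rf_*\FF[r+2]$ has exactly one non-constant constituent $A$, counted with multiplicity. It occurs in perverse degree zero, and $DA\simeq A$.
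\end{lem}

\begin{proof}
Let $p\in P$. The set $R\cap f^{-1}(p)$ is finite, so there is an affine coordinate $u$ with $u(p)=0$ such that $du$ vanishes on none of the lines $df(T_xX)$, $x\in R\cap f^{-1}(p)$. Then $u\circ f$ is smooth over a neighbourhood of $p$. By (V), the vanishing cycles of $K$ with respect to $u$ are zero near $p$, and so are those of each constituent. Hence no constituent is supported at a point.

Let $j:U\to P$ be the inclusion. The cohomology sheaves of $K$ are locally constant on $U$. Therefore, outside a finite set, every constituent has one of two forms. It is either $j_*V[2]$, where $V$ is an irreducible local system on $U$, or $\mathcal L[1]$, where $\mathcal L$ is an irreducible local system on an open part of $B$.

Let $L$ be a general line and $p\in L\cap B$. The sheaf $(j_*V)|_L$ has no sections with finite support. Consequently, the restriction to $L$ of any constituent, shifted by $[-1]$, is perverse. The dimension of its space of vanishing cycles at $p$ is
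$$\operatorname{rk}V-\dim(j_*V)_p\qquad\text{or}\qquad\operatorname{rk}\mathcal L ,$$
respectively. This number is zero only for the constant constituent. Indeed, a local system on $U$ which is unramified along $B$ extends to $P$ by purity of the branch locus, and $P$ is simply connected.

The variety $f^{-1}(L)$ is non-singular, and its morphism to $L$ has exactly one critical point over $p$, which is non-degenerate. So the vanishing cycles of $K|_L[-1]$ at $p$ are one-dimensional and lie in perverse degree zero \cite[Exp.~XV]{SGA}. By the exactness in (V), there is exactly one non-constant constituent, and it lies in degree zero. It is self-dual because $DK\simeq K$.
\end{proof}

Denote by $K_i$ and $A_i$ the objects of Lemma \ref{const} for the morphism $f_i$.

\begin{lem}\label{van}
We have $H^j(P,A_1\otimes A_2)=0$ for $j\leq -3$.
\end{lem}

\begin{proof}
Since $A_i$ is perverse, $H^j(P,A_i)=0$ for $j<-2$. Since it is simple and non-constant, also $H^{-2}(P,A_i)=\Hom(\FF[2],A_i)=0$. By the K\"unneth formula,
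\begin{equation}\label{kun}
H^j(P\times P,A_1\boxtimes A_2)=0\qquad\text{for } j\leq -3.
\end{equation}

Write the points of $\PP^5$ as $[v_1:v_2]$ with $v_i\in k^3$, and let $J\subset\PP^5$ be the open set where $v_1\neq 0$ and $v_2\neq 0$. The natural map $q:J\to P\times P$ is a $\mathbb G_m$-bundle. The plane $\Pi=\{v_1=v_2\}$ lies in $J$, and $q$ maps it isomorphically onto the diagonal. The complex $q^*(A_1\boxtimes A_2)[1]$ is perverse, so its derived direct image $E$ under $J\to\PP^5$ belongs to ${}^pD^{\geq 0}$. By (\ref{kun}) and the Gysin sequence of $q$, we have $H^j(\PP^5,E)=0$ for $j\leq -4$.

The set $\PP^5\setminus\Pi$ is a union of three affine open sets. By (A) and the Mayer--Vietoris spectral sequence, $H^j_c(\PP^5\setminus\Pi,E)=0$ for $j\leq -3$. The exact sequence
$$H^j(\PP^5,E)\to H^j(\Pi,E|_\Pi)\to H^{j+1}_c(\PP^5\setminus\Pi,E)$$
now gives $H^j(\Pi,E|_\Pi)=0$ for $j\leq -4$. It remains to note that $E|_\Pi=(A_1\otimes A_2)[1]$.
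\end{proof}

Let $\Delta:P\to P\times P$ be the diagonal embedding. For a complex $E$ on $P\times P$, multiplication by the class of the diagonal in $H^4_{\Delta}(P\times P,\FF)$ defines maps
$$\alpha^j_E:H^{j-4}(P,\Delta^*E)\to H^j(P,\Delta^!E).$$
They are natural in $E$ and compatible with long exact sequences. Put
$$m(E)=\dim\coker\alpha^0_E+\dim\ker\alpha^1_E .$$
We compute $m(K_1\boxtimes K_2)$ in two ways.

\begin{lem}\label{hom}
We have $m(K_1\boxtimes K_2)=\dim\Hom(A_1,A_2)$.
\end{lem}

\begin{proof}
Call $E$ {\it negligible} if all the maps $\alpha^j_E$ are bijective. A complex pulled back from one factor of $P\times P$ is negligible by relative purity, since $\Delta$ is a section of the smooth projection onto that factor. By the five lemma, $M\boxtimes M'$ is negligible whenever $M$ or $M'$ has only constant constituents.

Suppose that a morphism $E\to E'$ has a negligible cone $E''$. A chase in the two long exact sequences gives an exact sequence
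$$0\to\coker\alpha^0_E\to\coker\alpha^0_{E'}\to\ker\alpha^1_E\to\ker\alpha^1_{E'}\to 0 .$$
Its middle map is obtained by passing to $E''$, applying $(\alpha^0_{E''})^{-1}$, and taking the coboundary. It follows that $m(E)=m(E')$.

By Lemma \ref{const}, $A_i$ is a quotient of a perverse subsheaf $M_i$ of ${}^pH^0(K_i)$, and the cone of each arrow in
$$K_i\longleftarrow{}^p\tau_{\leq 0}K_i\longrightarrow{}^pH^0(K_i)\longleftarrow M_i\longrightarrow A_i$$
has only constant constituents. Changing one factor at a time, we obtain $m(K_1\boxtimes K_2)=m(A_1\boxtimes A_2)$.

For $E=A_1\boxtimes A_2$, the sources of $\alpha^0_E$ and $\alpha^1_E$ are zero by Lemma \ref{van}. Therefore $m(E)=\dim H^0(P,\Delta^!E)$. Finally,
$$\Delta^!(A_1\boxtimes A_2)=R\mathcal Hom(DA_1,A_2),$$
and $DA_1\simeq A_1$.
\end{proof}

\begin{lem}\label{local}
Assume that $\FF=\FF_2$ or that $s$ is even. Then
$$m(K_1\boxtimes K_2)=\dim H^0(R,\mathcal E)$$
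for a local system $\mathcal E$ of rank one on $R$. If $s$ is even, $\mathcal E$ is the sign local system of the double covering in Lemma \ref{sing}.
\end{lem}

\begin{proof}
Let $\iota:Z\to X_1\times X_2$ be the inclusion, and put
$$M=\iota^!\FF[4]=(D\FF_Z)[-2s].$$
The inverse image of the class of the diagonal is a morphism $\tau:\FF_Z\to M$. We have $K_1\boxtimes K_2=R(f_1\times f_2)_*\FF[s+2]$. By proper base change, the map $\alpha^j$ for this complex is the map
$$H^{s-2+j}(Z,\FF)\to H^{s-2+j}(Z,M)$$
induced by $\tau$. Thus, if $T$ is a cone of $\tau$, then
\begin{equation}\label{cone}
m(K_1\boxtimes K_2)=\dim H^{s-2}(Z,T).
\end{equation}
By the transversality in Lemma \ref{sing}, $\tau$ is an isomorphism on $Z\setminus R$, so $T$ is supported on $R$.

Put $Q^*=Q\setminus\{0\}$. By the local description in Lemma \ref{sing}, the sheaves $\mathcal H^j(M)|_R$ are locally constant, with stalks dual to
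$$H^{2s-2-j}_{\{0\}}(Q,\FF)=\widetilde H^{2s-3-j}(Q^*,\FF).$$
In particular, they vanish for $j<0$. The map $\FF_Z\to\mathcal H^0(M)$ is injective, since it is an isomorphism on a dense open set.

If $s=2$, then $Q^*$ consists of two copies of $\mathbb G_m$, and $\mathcal H^0(M)|_R$ is the permutation local system on the two branches. Hence $\mathcal H^0(T)$ is the sign local system, and $T$ has no cohomology in negative degrees.

If $s\geq 3$, then $Q^*$ is a $\mathbb G_m$-bundle over a smooth projective quadric $\overline Q$ of dimension $s-2$. By the Gysin sequence, $H^{2s-3}(Q^*,\FF)=\FF$ and $H^j(Q^*,\FF)=0$ for $s-1<j<2s-3$. The group $H^{s-1}(Q^*,\FF)$ is also one-dimensional. For even $s$ it is the kernel of the hyperplane class on $H^{s-2}(\overline Q,\FF)$, spanned by the difference of the two rulings. For odd $s$ it is the cokernel of $H^{s-3}(\overline Q,\FF)\to H^{s-1}(\overline Q,\FF)$; in the standard generators this map is multiplication by $2$, and $\FF=\FF_2$ in this case.

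In all cases $\mathcal H^j(T)=0$ for $j<s-2$, and $\mathcal E=\mathcal H^{s-2}(T)$ is as stated. The lemma follows from (\ref{cone}).
\end{proof}

Lemmas \ref{hom} and \ref{local} give
\begin{equation}\label{key}
\dim\Hom(A_1,A_2)=\dim H^0(R,\mathcal E).
\end{equation}
Since $A_1$ and $A_2$ are simple, they are isomorphic if and only if $\mathcal E$ is trivial.

\smallskip
{\it Case $\FF=\FF_2$.} The group $\FF_2^*$ is trivial, so $\mathcal E$ is trivial and $A_1\simeq A_2$. By Lemma \ref{const}, $A_i|_U=\overline V(f_i)[2]$. This proves (a), and shows that $\overline V(f_i)$ is irreducible or zero.

\smallskip
{\it Case $\FF=\QQ$ and $r_1\equiv r_2\pmod 2$.} By (\ref{key}) and Lemma \ref{sing}, $A_1\simeq A_2$ if and only if $h(f_1)=h(f_2)$.

The group $\pi_1(U)$ is generated by simple loops around $B$, and these are conjugate because $B$ is irreducible. Such a loop $\gamma$ acts on the middle cohomology of a fibre of $f_i$ by the Picard--Lefschetz formula
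\begin{equation}\label{PL}
\gamma x=x+\varepsilon_{r_i}(x,\delta_i)\,\delta_i ,
\end{equation}
where $\delta_i$ is its vanishing cycle and $\varepsilon_r=\pm1$ depends only on $r$. By Deligne's semisimplicity theorem \cite[4.2.6]{De} and Lemma \ref{const}, the local system $R^{r_i}f_{i*}\QQ|_U$ is the direct sum of its invariant part and $A_i|_U[-2]$. The second summand is spanned by the images of the operators $\gamma-1$. Hence
$$V(f_i)\otimes\QQ=A_i|_U[-2].$$
This is the orthogonal complement of the invariant part, and so it is a subvariation of Hodge structure. If it is non-zero, $A_i$ is its intermediate extension. The converse statement in (b) follows.

Now let $h(f_1)=h(f_2)$. We may assume that the $V(f_i)$ are non-zero. There is an isomorphism of local systems $\varphi:V(f_1)\otimes\QQ\to V(f_2)\otimes\QQ$. It respects the image of $\gamma-1$, so after multiplying it by a rational number we have $\varphi(\delta_1)=\delta_2$. The lattice $V(f_i)$ is spanned by the orbit of $\delta_i$, and therefore $\varphi(V(f_1))=V(f_2)$. Formula (\ref{PL}) gives
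$$\varepsilon_{r_1}(x,\delta)=\varepsilon_{r_2}(\varphi x,\varphi\delta)$$
for every vanishing cycle $\delta$. This is the assertion about intersection forms.

By the theorem of the fixed part \cite[4.1]{De}, the homomorphisms of local systems $V(f_1)\otimes\QQ\to V(f_2)\otimes\QQ$ form a rational Hodge substructure of weight $r_2-r_1$ in the space of homomorphisms of the stalks. By (\ref{key}) it is one-dimensional, so it has type $(l,l)$ with $l=(r_2-r_1)/2$. Thus $\varphi$ is an isomorphism of variations of Hodge structure up to a Tate twist. This proves (b).

\smallskip
{\it Case $r_1=r_2=1$.} The fibres of $f_i$ are local complete intersection curves with isolated singularities, hence reduced. So the Stein factorization of $f_i$ is unramified over $\PP^2$, and the fibres are connected.

By the assumption in (c), $V(f_1)=R^1f_{1*}\ZZ|_U$. By (b), $V(f_2)$ is a non-zero unimodular sublattice of $R^1f_{2*}\ZZ|_U$, and therefore an orthogonal direct summand of this variation of Hodge structure. The Jacobian of a smooth connected curve is indecomposable as a principally polarized abelian variety. Hence $V(f_2)=R^1f_{2*}\ZZ|_U$.

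An abelian scheme over $U$ is determined by its variation of Hodge structure \cite[4.4.3]{De}, so the polarized Jacobians of the two families are isomorphic over $U$. By the Torelli theorem over a perfect field \cite[Corollary 12.2]{Mi}, curves of genus at least two with isomorphic polarized Jacobians are isomorphic over that field. Thus the generic fibres of $f_1$ and $f_2$ are isomorphic over $\CC(\PP^2)$.

Over a smooth point of $B$, the fibre of $f_i$ has one node. It is irreducible because $\delta_i\neq 0$. So both families are stable over $P^0=\PP^2\setminus\operatorname{Sing}B$. The scheme of isomorphisms between two stable families is finite over the base \cite[Theorem 1.11]{DM}. Since $P^0$ is normal, the isomorphism of the generic fibres extends over $P^0$.

Finally, if all fibres are irreducible, then $\omega_{X_i}$ is $f_i$-ample, and
$$X_i=\operatorname{Proj}\bigoplus_{l\geq 0}f_{i*}\omega_{X_i}^{\otimes l}.$$
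The complement of $f_i^{-1}(P^0)$ has codimension two in $X_i$, so these two sheaves of algebras are isomorphic. This proves (c). \qed

\medskip
The first consequence is Chisini's Conjecture, with no restriction on the characteristic other than $\operatorname{char}k\neq 2$.

\begin{cor}\label{chis}
Let $f_i:S_i\to\PP^2$, $i=1,2$, be generic morphisms of surfaces over $k$ with the same discriminant curve. If $\deg f_1\geq 5$, then $f_1$ and $f_2$ are equivalent. More precisely, if they are not equivalent, then one of them has degree $4$ and the other has degree $3$ or $4$.
\end{cor}

\begin{proof}
Let $N_i=\deg f_i$, and let $\rho_i:\pi_1(U)\to\mathfrak S_{N_i}$ be the monodromy of $f_i$. Since $F_{zz}\neq 0$ at a general point of $R$, each inertia group along $B$ acts through a transposition. These transpositions generate the image of $\rho_i$, because $\PP^2$ has no non-trivial connected covering which is unramified in codimension one. The image is transitive, so it is $\mathfrak S_{N_i}$.

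Let $W_N$ be the space of vectors in $\FF_2^N$ with zero sum of coordinates, taken modulo $(1,\dots,1)$ if $N$ is even. We have $W_2=0$. For $N\geq 3$ the $\mathfrak S_N$-module $W_N$ is irreducible. Indeed, if $x_a\neq x_b$, then $x+(ab)x=e_a+e_b$, and the orbit of this vector spans $W_N$. The other composition factors of $\FF_2^N$ are trivial, so $\overline V(f_i)=W_{N_i}$.

A $3$-cycle acts non-trivially on $W_N$. Hence the action of $\mathfrak S_N$ is faithful for $N=3$ and for $N\geq 5$, while for $N=4$ its image is $GL_2(\FF_2)\simeq\mathfrak S_3$. By Theorem \ref{main}(a), the images of $\pi_1(U)$ in $GL(W_{N_1})$ and $GL(W_{N_2})$ have the same order. So if one degree is $4$, the other is $3$ or $4$.

If neither degree is $4$, then $N_1=N_2=N$. A double plane is determined by its branch curve, so assume $N\geq 3$. By (a) and faithfulness, $\ker\rho_1=\ker\rho_2$. Thus $\rho_2=\sigma\circ\rho_1$ for an automorphism $\sigma$ of $\mathfrak S_N$. It takes a transposition to a transposition, so it is inner. The coverings are therefore isomorphic over $U$, and hence over $\PP^2$, since $S_i$ is the normalization of $\PP^2$ in $k(S_i)$.
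\end{proof}

In characteristic $2$, even a general projection of a general quintic surface is not determined by its discriminant. Let $\Phi=z^5+a_1z^4+\dots+a_5$, where $a_j$ is a general ternary form of degree $j$, and let $l$ be a general linear form on $\PP^2$. Since $\Phi_{zz}=0$, the polynomials $\Phi$ and $\Phi+l\Phi_z$ have the same derivative $\Phi_z=z^4+a_2z^2+a_4$ and the same resultant with it. An isomorphism over $\PP^2$ between the two smooth quintics preserves $\mathcal O(1)$, so it is a substitution $z\mapsto az+b$ with $a\in k^*$ and $b$ a linear form. Differentiation gives $\Phi_z(az+b)=a^4\Phi_z(z)$, whence $a=1$ and $b^2(b^2+a_2)=0$. Thus $b=0$, which is impossible for $l\neq 0$.

For hyperelliptic families, and so for all families of genus two with irreducible general singular fibre, the double covering of $B$ is not needed.

\begin{cor}\label{hyp}
Let $k=\CC$, and let $f_1,f_2$ be generic morphisms of threefolds with the same discriminant curve $B$. Assume that their smooth fibres are hyperelliptic curves of genera $g_1,g_2\geq 2$, and that their fibres over a general point of $B$ are irreducible. Then the two families are isomorphic over the complement of a finite subset of $\PP^2$.
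\end{cor}

\begin{proof}
Consider one of the families, of genus $g$. Near a general point of $B$ it is stable, so the hyperelliptic involution extends. The quotient is a $\PP^1$-bundle, since the fibres are irreducible. As the total space is non-singular and the fibre has one node, the family is locally given by
$$w^2=(z^2-t)\,\Psi(z),$$
where $t$ is a local equation of $B$ and the roots of $\Psi$ are simple and non-zero. Therefore the monodromy group of the $2g+2$ Weierstrass points is generated by conjugate transpositions. It is the full symmetric group on one orbit, of size $N$ say, and it fixes the remaining points.

Let $Y$ be the normalization of $\PP^2$ in the splitting field of the Weierstrass points $z_1,\dots,z_{2g+2}$. The cross-ratios
$$\lambda=\frac{(z_a-z_b)(z_c-z_d)}{(z_a-z_d)(z_c-z_b)}$$
are rational functions on $Y$, invertible over $U$. Along a curve of $Y$ with inertia group generated by $(ab)$, the difference $z_a-z_b=\pm2\sqrt t$ has a simple zero, and all other differences are units. Hence the divisors of all cross-ratios are determined by the monodromy. If $z_c,z_d$ were both fixed by the monodromy and $z_a,z_b$ were not, $\lambda$ would have zeros and no poles. So $N=2g+1$ or $N=2g+2$, and in particular $N\geq 5$.

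The mod $2$ first cohomology of the fibre is the module $W_{2g+2}$ on the Weierstrass points. Thus $\overline V(f_i)=W_{N_i}$. As in Corollary \ref{chis}, we conclude that $N_1=N_2$ and that the two monodromies are conjugate. In particular $g_1=g_2$, the surface $Y$ is the same for both families, and their Weierstrass points can be numbered compatibly.

Let $\lambda_1,\lambda_2$ be corresponding cross-ratios. They are non-constant, since at least three of the four points lie in the large orbit. The function $1-\lambda_i$ is also a cross-ratio. Comparing divisors, we get $\lambda_2=c\lambda_1$ and $1-\lambda_2=c'(1-\lambda_1)$ with constants $c,c'$. Hence $\lambda_1=\lambda_2$.

It follows that there is an isomorphism between the quotients of the generic fibres which matches the numbered Weierstrass points. It is unique, so it is defined over $\CC(\PP^2)$. The generic fibres are therefore quadratic twists of one another, and their first cohomology local systems differ by the corresponding character of order at most two. The local monodromies of both families along every curve in $\PP^2$ are unipotent. So this character is unramified, and hence trivial. The isomorphism of the generic fibres extends as in the proof of Theorem \ref{main}(c).
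\end{proof}

The hypothesis on vanishing cycles in Theorem \ref{main}(c) can be checked on the total space.

\begin{cor}\label{count}
Let $k=\CC$. Consider the generic families $f:X\to\PP^2$ of curves of genus at least two with a given discriminant curve $B$, such that $H_1(X,\ZZ)=0$ and the class of $f^*\mathcal O(1)$ is primitive in $H^2(X,\ZZ)$. Each of them is determined over $U$ by its double covering of $B$. All of them have the same genus and the same monodromy on the $2$-torsion points of the Jacobian. Up to isomorphism over $U$, there are at most $2^{2g(B)}$ of them, where $g(B)$ is the geometric genus of $B$.
\end{cor}

\begin{proof}
Suppose that the vanishing cycles do not generate $H_1(C,\ZZ)$ for a smooth fibre $C$. Then for some prime $\ell$ a non-zero class in $H^1(C,\FF_\ell)$ vanishes on all of them. It extends to a section of $R^1f_*\FF_\ell$ over $P^0=\PP^2\setminus\operatorname{Sing}B$. Removing a subset of codimension two from a smooth variety changes neither $H^1$ nor $H^2$, so the Leray spectral sequence gives an exact sequence
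$$H^1(X,\FF_\ell)\to H^0(P^0,R^1f_*\FF_\ell)\to H^2(\PP^2,\FF_\ell)\to H^2(X,\FF_\ell).$$
By assumption, the first group is zero and the last map is injective. This is a contradiction, so Theorem \ref{main}(c) applies.

By (\ref{PL}), a non-zero invariant subspace of $H^1(C,\FF_2)$ contains a vanishing cycle, and therefore all of them. Thus $\overline V(f)=R^1f_*\FF_2|_U$, and the second assertion follows from Theorem \ref{main}(a). The bound follows from Lemma \ref{sing}, since the ratio of two classes $h(f)$ defines an unramified double covering of $R$.
\end{proof}

We now show that $B$ alone does not determine every generic family of curves. Take two of the quadruple coverings branched over the dual of a smooth cubic. Their classes $h$ differ. Otherwise, by Theorem \ref{main}(b), their monodromy homomorphisms would have the same kernel, and all automorphisms of $\mathfrak S_4$ are inner. So the double covering in Lemma \ref{sing} is connected.

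Pull both coverings back by a morphism $\PP^2\to\PP^2$ given by forms of degree $e\geq 2$, followed by a general projective transformation. By Kleiman's transversality theorem \cite{Kl} and the Fulton--Hansen theorem (see \cite{FL}), the pull-backs of the two surfaces, of the ramification curve and of its double covering are non-singular and connected. We obtain generic coverings $\psi_i:S_i\to\PP^2$ with a common branch curve $B'$ of degree $6e$ and with $h(\psi_1)\neq h(\psi_2)$.

Let $X_i$ be the threefold of pairs $(x,L)$, where $x\in S_i$ and $L$ is a line through $\psi_i(x)$. Its projection $f_i$ to the dual plane is a family of curves of genus $3e-3$. If $\psi_i$ is written as in (\ref{loc}) and $L$ is the line $y=pu+q$, then $f_i$ is given by
$$(p,u,z)\mapsto(p,q),\qquad q=F(u,z)-pu .$$
Its critical scheme $F_z=0$, $F_u=p$ is isomorphic to that of $\psi_i$. Its map $\nu=(p,q,-u)$ is the map $\nu$ of $\psi_i$ with points and lines interchanged. By biduality, $f_i$ is generic and its discriminant curve is the dual of $B'$. The Hessian determinant of $F-pu$ in the variables $u,z$ equals $F_{zz}\cdot d^2y/du^2$, where the derivative is taken along $B'$. Therefore $h(f_1)/h(f_2)=h(\psi_1)/h(\psi_2)\neq 1$, and $f_1,f_2$ are not equivalent. We do not know whether such pairs exist under the hypothesis on vanishing cycles made in Theorem \ref{main}(c).

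Finally, the results pass to bases of higher dimension. Let $k=\CC$. Call a morphism $f:X\to\PP^n$ of a non-singular projective variety generic if its critical values form a hypersurface $B$ and its restriction over a general plane is generic. The invariants $\overline V(f)$, $V(f)$ and $h(f)$ are defined as before, with $u=(u_1,\dots,u_{n-1})$.

\begin{cor}
Parts {\rm (a)} and {\rm (b)} of Theorem \ref{main} hold for generic morphisms to $\PP^n$, $n\geq 2$. If the smooth locus of the normalization of $B$ has no connected unramified double covering, then the condition $h(f_1)=h(f_2)$ in {\rm (b)} is automatic.
\end{cor}

\begin{proof}
For a general plane $\Pi$, the map $\pi_1(\Pi\setminus B)\to\pi_1(\PP^n\setminus B)$ is surjective by Zariski's theorem. So restriction to $\Pi$ changes neither the composition factors of a local system nor the homomorphisms between two local systems. By Bertini's theorem, $h(f_1)/h(f_2)$ is a square if and only if its restriction to $B\cap\Pi$ is a square. Thus the statements about local systems, lattices and forms follow from the case $n=2$, and the statement about Hodge structures follows again from the theorem of the fixed part.

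By Lemma \ref{sing}, the divisor of $h(f_1)/h(f_2)$ on the normalization of a general plane section of $B$ is even. The same is then true on the normalization of $B$. So the square root of this ratio defines an unramified double covering of the smooth locus of the normalization, which proves the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} S.~Yu.~Arakelov, {\it Families of algebraic curves with fixed degeneracies}, Math. USSR Izv. {\bf 5} (1971), 1277--1302.

\bibitem{AM} M.~Artin and D.~Mumford, {\it Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) {\bf 25} (1972), 75--95.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, {\it Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem{Cap} L.~Caporaso, {\it On certain uniformity properties of curves over function fields}, Compositio Math. {\bf 130} (2002), 1--19.

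\bibitem{Cat} F.~Catanese, {\it On a problem of Chisini}, Duke Math. J. {\bf 53} (1986), 33--42.

\bibitem{Chi} O.~Chisini, {\it Sulla identit\`a birazionale delle funzioni algebriche di due variabili dotate di una medesima curva di diramazione}, Rend. Ist. Lombardo {\bf 77} (1944), 339--356.

\bibitem{DS} A.~D'Agnolo and P.~Schapira, {\it The Radon--Penrose correspondence. II. Line bundles and simple $\mathcal D$-modules}, J. Funct. Anal. {\bf 153} (1998), 343--356.

\bibitem{De} P.~Deligne, {\it Th\'eorie de Hodge. II}, Publ. Math. IH\'ES {\bf 40} (1971), 5--57.

\bibitem{SGA} P.~Deligne and N.~Katz, {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 II), Lecture Notes in Math. {\bf 340}, Springer, 1973.

\bibitem{DM} P.~Deligne and D.~Mumford, {\it The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES {\bf 36} (1969), 75--109.

\bibitem{FL} W.~Fulton and R.~Lazarsfeld, {\it Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. {\bf 862}, Springer, 1981, 26--92.

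\bibitem{Ill} L.~Illusie, {\it Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque {\bf 223} (1994), 9--57.

\bibitem{KS} M.~Kashiwara and P.~Schapira, {\it Sheaves on manifolds}, Springer, 1990.

\bibitem{Kl} S.~Kleiman, {\it The transversality of a general translate}, Compositio Math. {\bf 28} (1974), 287--297.

\bibitem{Ku1} Vik.~S.~Kulikov, {\it On Chisini's conjecture}, Izv. Math. {\bf 63}:6 (1999), 1139--1170.

\bibitem{Ku2} Vik.~S.~Kulikov, {\it On Chisini's conjecture. II}, Izv. Math. {\bf 72}:5 (2008), 901--913.

\bibitem{Ku3} Vik.~S.~Kulikov, {\it Theorems of Chisini type}, arXiv:2306.10481.

\bibitem{Ku4} Vik.~S.~Kulikov, {\it On finite covers of projective spaces, generic outside of codimension three}, arXiv:2610.36908.

\bibitem{Mi} J.~S.~Milne, {\it Jacobian varieties}, in: Arithmetic Geometry, Springer, 1986, 167--212.

\bibitem{Nem} S.~Yu.~Nemirovski, {\it Kulikov's theorem on the Chisini conjecture}, Izv. Math. {\bf 65}:1 (2001), 71--74.

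\end{thebibliography}

\end{document}
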